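\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage[centering,vscale=0.74,hscale=0.72]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cons}[thm]{Construction}
\newtheorem{rem}[thm]{Remark}
\newtheorem{context}[thm]{Context}
\numberwithin{equation}{subsection}

\newcommand{\Ql}{\mathbb{Q}_\ell}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\Kb}{\bar K}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\un}{\mathrm{u}}
\newcommand{\nun}{\mathrm{nu}}
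\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title{Linking Classes of Isolated Singularities and Weight-Monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Deligne's weight-monodromy conjecture for the generic fibre of a regular flat zero locus of an ample vector bundle on an arbitrary smooth projective scheme over the integers of a $p$-adic field. No assumption is made on $p$, on the dimension or on the ramification. More generally, for a regular proper model whose special fibre has isolated singularities, we show that the conjecture is equivalent to the local invariant cycle theorem in the middle degree, and that its validity depends only on the special fibre. The proof rests on a linking class attached to a singular divisor in a regular scheme, which turns out to be the same in equal and in mixed characteristic.
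\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The purpose of this paper is to prove new cases of the \emph{weight-monodromy conjecture} in mixed characteristic, by reducing them to a property of the special fibre which can be tested in characteristic $p$. Let $K$ be a finite extension of $\mathbb{Q}_p$, with inertia group $I$, and let $\ell\neq p$ be a prime. Deligne's conjecture \cite{Del71} predicts that, for a smooth proper $K$-variety $X_K$, the $j$-th graded piece of the monodromy filtration of $H^i(X_{\Kb},\Ql)$ is pure of weight $i+j$. In equal characteristic this is a theorem \cite{Del80,Ito05a}. In mixed characteristic, Scholze \cite{Sch12} proved it for complete intersections in toric varieties by tilting the ambient variety. An arbitrary ambient variety, even one with good reduction, is not known to admit a tilt suitable for this argument.

We will not tilt the ambient variety. Suppose that $X_K$ has a regular proper flat model $X$, of relative dimension $n\geq 2$, whose geometric special fibre $Z$ is smooth outside a finite set $\Sigma$. Pushing a class forward from $Z$ to $X$, and restricting it back to $Z$, gives a map
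$$\gamma: H^{n-1}(Z\setminus\Sigma,\Ql)\longrightarrow H^{n+1}(Z,\Ql(1)).$$
Since the normal bundle of $Z$ is trivial, $\gamma$ vanishes on the subspace $H^{n-1}(Z,\Ql)$. One should think of $\gamma$ as the sum of the linking forms of the singular points.

The first ingredient of the paper (see Section \ref{sec-linking}) is that \emph{$\gamma$ depends only on $Z$}. It does not change if $X$ is replaced by another regular scheme having $Z$ as a fibre, even by one of characteristic $p$. The reason is local. Near a point of $\Sigma$, the scheme $X$ is defined in $\bA^{n+1}$ by an equation $\pi+h=0$, where $\pi$ is a uniformizer and $h$ lies in the square of the maximal ideal. The hypersurfaces $\pi+sh=0$, for $s\in\bA^1$, all contain $Z$ and are all regular along it, and the one with $s=0$ has characteristic $p$.

The second ingredient (see Section \ref{subsec-criterion}) is that \emph{$\gamma$ controls the conjecture}. We prove in Theorem \ref{thm-criterion} that the following three statements are equivalent:
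\begin{itemize}
\item the weight-monodromy conjecture holds for $X_K$;
\item the specialization map $H^n(Z,\Ql)\to H^n(X_{\Kb},\Ql)^I$ is surjective;
\item the kernel of $\gamma$ is exactly $H^{n-1}(Z,\Ql)$.
\end{itemize}
Here Scholze's theorem is used only for auxiliary hypersurfaces of projective space, in order to find the weights of the vanishing cycles. The third statement concerns a variety over $\bar{\mathbb{F}}_p$. In Section \ref{sec-charp} we deduce it from the decomposition theorem when $Z$, or a suitable cover of $Z$, moves in a family of characteristic $p$ with smooth total space.

Together, these facts give the following result.

\medskip
\noindent\textbf{Main Theorem.} (see Theorem \ref{thm-main}) \emph{Let $Y$ be a smooth projective $\cO_K$-scheme of pure relative dimension $n+r$, and let $X\subset Y$ be the zero scheme of a section of an ample vector bundle of rank $r$. If $X$ is regular, and flat of pure relative dimension $n$ over $\cO_K$, then the weight-monodromy conjecture holds for $X_K$, in every degree and for every $\ell\neq p$.}
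\medskip

In particular, the conjecture holds for regular flat complete intersections of ample divisors in any smooth projective $\cO_K$-scheme. Nothing is assumed about the singularities of the special fibre, and inertia may act wildly. The same method applies when $Z$ is an ample divisor on a smooth variety which need not lift to characteristic zero (Theorem \ref{thm-cases}). It also applies to all regular projective models with isolated singularities and a given Hilbert polynomial, once $K$ is sufficiently ramified (Corollary \ref{cor-ramified}).

\begin{rem}
We do not prove the conjecture in general, nor for all regular models with isolated singularities. For the latter we obtain only the equivalence above. The Main Theorem does not contain Scholze's theorem: it allows any ambient scheme with good reduction, but it requires the model $X$ to be regular.
\end{rem}

\noindent\textbf{Related works.} In mixed characteristic, the conjecture is known for curves and abelian varieties by Grothendieck, and for surfaces by Rapoport--Zink \cite{RZ82} and de Jong \cite{dJ96}; see \cite{Ill94} for a survey. Ito proved it for certain semistable threefolds and for $p$-adically uniformized varieties \cite{Ito04,Ito05b}. The results closest to the Main Theorem are Scholze's theorem and its extension by Wear \cite{Wea20} to complete intersections in abelian varieties. For semistable models, the principle that the question depends only on the special fibre, with its logarithmic structure, goes back to Nakayama \cite{Nak00}.

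A local form of the conjecture, for nearby cycles, was studied with perfectoid methods by Hansen and Zavyalov \cite{HZ23}. Proposition \ref{prop-local-purity} is a statement of this kind, and we claim no novelty for it. Its proof uses the classical device of placing a germ on a projective variety, as in \cite{Org03}.

Blanc, Robalo, To\"en and Vezzosi \cite{BRTV18} describe the inertia-invariant vanishing cycles of a regular model through the failure of purity along the special fibre, and hence through the singularity category of that fibre. Construction \ref{cons-linking} uses the same purity morphism. The class it produces is an $\ell$-adic relative of Hochster's theta pairing \cite{Hoc81}, which Buchweitz and van Straten \cite{BvS12} identified over $\mathbb{C}$ with a linking form.

\medskip
\noindent\textbf{Conventions.} We write $k=\bar{\mathbb{F}}_p$ and $\Lambda=\Ql$. Cohomology has coefficients in $\Lambda$ unless others are shown. We denote by $\cO$ the strict henselization of $\cO_K$, with residue field $k$ and uniformizer $\pi$. All schemes are excellent $\cO$-schemes of finite dimension. We use the six operations on constructible $\Lambda$-complexes \cite[\S 6.7]{BS15}, and functors are derived. By \emph{purity} we mean Gabber's theorem \cite{Fuj02}: for a closed immersion $i$ of regular schemes of pure codimension $c$, the cycle class $\Lambda\to i^!\Lambda(c)[2c]$ is an isomorphism.

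\section{Linking classes of isolated singularities}
\label{sec-linking}

\begin{context}
\label{ctx-Z}
In this section $Z$ is a separated $k$-scheme of finite type and of pure dimension $n\geq 2$. Its singular locus $\Sigma$ is finite, and its local rings are quotients of regular local rings by one element. We write $j:U=Z\setminus\Sigma\to Z$ for the inclusion and $Z_{(x)}$ for the henselization at $x\in\Sigma$.
\end{context}

\subsection{Review of the intersection complex}

Put
$$\cI=\tau_{\leq n-1}j_*\Lambda,\qquad \cV=\mathcal{H}^{n-1}(j_*\Lambda).$$
Then $\cI[n]$ is the intersection complex of $Z$, and $\cV$ is supported on $\Sigma$. As $Z$ is a local complete intersection, $\Lambda[n]$ is perverse \cite[III.6.5]{KW01}, so $H^a_x(Z)=0$ for $a<n$ and $x\in\Sigma$. We therefore have a distinguished triangle
\begin{equation}
\label{eq-triangle}
\Lambda\longrightarrow\cI\longrightarrow\cV[1-n]\longrightarrow\Lambda[1].
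\end{equation}
By the definition of $\cI$ we have $H^{n-1}(Z,\cI)=H^{n-1}(U)$. The triangle gives an identification $H^{n+1}(Z)=H^{n+1}(Z,\cI)$ and an exact sequence
\begin{equation}
\label{eq-defect}
0\longrightarrow H^{n-1}(Z)\longrightarrow H^{n-1}(U)\longrightarrow\bigoplus_{x\in\Sigma}\cV_x .
\end{equation}

The next lemma will let us compare certain morphisms locally.

\begin{lem}
\label{lem-local-global}
Let $g:\cI\to\Lambda(1)[2]$ be a morphism whose composite with $\Lambda\to\cI$ is zero. If the restriction of $g$ to $Z_{(x)}$ is zero for every $x\in\Sigma$, then $g=0$.
\end{lem}

\begin{proof}
By \eqref{eq-triangle}, $g$ is induced by an element
$$(h_x)_x\in\Hom(\cV[1-n],\Lambda(1)[2])=\bigoplus_{x\in\Sigma}\Hom(\cV_x,H^{n+1}_x(Z)(1)).$$
The summand indexed by $x$ is also the group $\Hom(\cV[1-n],\Lambda(1)[2])$ computed on $Z_{(x)}$. On $Z_{(x)}$, the kernel of the map from this group to $\Hom(\cI,\Lambda(1)[2])$ is a quotient of $H^1(Z_{(x)},\Lambda(1))$, which is zero. Hence every $h_x$ is zero.
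\end{proof}

\subsection{The linking class}

Let $T$ be one of the schemes $Z$, $Z_{(x)}$ or $Z_{(x)}\times\bA^1$. We keep the notation $\cI$ and $\cV$ for the pullbacks to $T$, and we write $\Sigma_T$ for the inverse image of $\Sigma$. It is a regular closed subscheme of codimension $n$, and $\cV$ is constant on each of its components.

\begin{cons}
\label{cons-linking}
Let $i:T\to W$ be the inclusion of an effective Cartier divisor in a regular scheme, and put $\omega_W=i^!\Lambda(1)[2]$. The cycle class of the divisor and the natural map $i^!\to i^*$ give morphisms
$$\Lambda\xrightarrow{\ \cl\ }\omega_W\xrightarrow{\ \epsilon\ }\Lambda(1)[2],$$
whose composite is the first Chern class of the normal bundle.

We claim that $\cl$ extends uniquely along $\Lambda\to\cI$. By \eqref{eq-triangle}, it suffices to see that $\Hom(\cV[1-n],\omega_W[a])=0$ for $a=0,1$. This group is a direct sum, over the components $C$ of $\Sigma_T$, of copies of $H^{n+1+a}_C(W)(1)$. Each $C$ is regular of codimension $n+1$ in $W$, and $n+1+a<2n+2$. So these groups vanish by purity.

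We denote the extension by $\widetilde{\cl}:\cI\to\omega_W$, and we define the \emph{linking class} of $T$ in $W$ to be
$$g_W=\epsilon\circ\widetilde{\cl}:\ \cI\longrightarrow\Lambda(1)[2].$$
\end{cons}

\begin{lem}
\label{lem-base-change}
Let $T_1\subset W_1$ and $T_2\subset W_2$ be as in Construction \ref{cons-linking}. Let $W_1\to W_2$ be a morphism such that $T_1=T_2\times_{W_2}W_1$, and such that the induced map $u:T_1\to T_2$ is a $Z$-morphism. Then $u^*g_{W_2}=g_{W_1}$.
\end{lem}

\begin{proof}
The base change morphism $\beta:u^*\omega_{W_2}\to\omega_{W_1}$ satisfies $\epsilon\circ\beta=u^*\epsilon$. It also satisfies $\beta\circ u^*\cl=\cl$, because the class of a Cartier divisor is compatible with pullback. Uniqueness of the extension gives $\beta\circ u^*\widetilde{\cl}=\widetilde{\cl}$, and the lemma follows.
\end{proof}

\begin{lem}
\label{lem-gysin}
For $T=Z$, the morphism $\widetilde{\cl}$ induces an isomorphism $H^{n-1}(U)\simeq H^{n+1}_Z(W)(1)$. Under this isomorphism, the map induced by $g_W$ on $H^{n-1}$ is the Tate twist of the natural map $H^{n+1}_Z(W)\to H^{n+1}(Z)$.
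\end{lem}

\begin{proof}
As above, $H^{n+1}_\Sigma(W)=H^{n+2}_\Sigma(W)=0$. Hence restriction to $U$ is an isomorphism on $H^{n-1}(Z,\omega_W)$, as it is on $H^{n-1}(Z,\cI)$. Over $U$ the morphism $\widetilde{\cl}$ equals $\cl$, which is an isomorphism by purity. The second assertion is the definition of $\epsilon$.
\end{proof}

\subsection{Comparison}

\begin{defn}
A \emph{regular smoothing} of $Z$ is a regular scheme $W$, flat and of finite type over a base $C$, with a $k$-isomorphism between $Z$ and the fibre over a closed point. Here $C$ is either a smooth $k$-curve or the spectrum of $\cO$, for some $p$-adic field $K$.
\end{defn}

\begin{prop}
\label{prop-local}
Let $W$ be a regular smoothing of $Z$ and let $x\in\Sigma$. The restriction of $g_W$ to $Z_{(x)}$ depends only on the $k$-scheme $Z_{(x)}$.
\end{prop}

\begin{proof}
Write $Z_{(x)}=\Spec R$. Since $x$ is a singular point, $R$ has embedding dimension $n+1$. Choose generators $x_0,\dots,x_n$ of its maximal ideal. They define a surjection $B_0\to R$, where $B_0$ is the henselization of $k[x_0,\dots,x_n]$ at the origin. This makes $Z_{(x)}$ a Cartier divisor in $W_0=\Spec B_0$. We will show that $g_W$ restricts to $g_{W_0}$. This is enough, because $W_0$ was chosen without reference to $W$.

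Let $A$ be the henselization of $\cO_{W,x}$. By Lemma \ref{lem-base-change}, the restriction of $g_W$ is $g_{\Spec A}$. Lift the $x_i$ to $A$. As $A$ is regular of dimension $n+1$, the lifts generate its maximal ideal. If $W$ is a $k$-scheme, they give an isomorphism $B_0\simeq A$ compatible with the maps to $R$, and we are done.

Suppose now that $W$ is flat over $\cO$. Let $(B,\fn)$ be the henselization of $\cO[x_0,\dots,x_n]$ at $(\pi,x_0,\dots,x_n)$, so that $B_0=B/\pi$. The lifts define a map $B\to A$. It comes from a morphism which is unramified at $x$, so it is surjective. Both rings are regular, hence $A=B/F$ with $F\in\fn\setminus\fn^2$, and $R=B/(\pi,F)$. The space $\fn/\fn^2$ has dimension $n+2$ and $R$ has embedding dimension $n+1$, so the classes of $\pi$ and $F$ in $\fn/\fn^2$ are proportional. After multiplying $F$ by a unit, we may write
$$F=\pi+h,\qquad h\in\fn^2.$$
Consider the scheme
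$$\mathcal{W}=\Spec B[s]/(\pi+sh).$$
The ideal $(\pi+sh,h)=(\pi,F)$ has height two in $B[s]$. So $h$ defines an effective Cartier divisor on $\mathcal{W}$, and this divisor is $T=Z_{(x)}\times\bA^1$.

We check that $\mathcal{W}$ is regular along $T$. Outside $\Sigma_T$ this holds because $T$ is regular there. At a prime $\mathfrak{p}\supset\fn B[s]$, the element $\pi$ is part of a regular system of parameters of $B[s]_{\mathfrak{p}}$ and $sh\in\mathfrak{p}^2$. Hence $\pi+sh$ is also part of such a system. We may therefore replace $\mathcal{W}$ by a regular open neighbourhood of $T$, and form the class
$$g_{\mathcal{W}}\in\Hom_{Z_{(x)}\times\bA^1}(\cI,\Lambda(1)[2]).$$
By homotopy invariance, this class is pulled back from $Z_{(x)}$. So its restrictions to $s=0$ and to $s=1$ are equal. The closed subschemes $s=0$ and $s=1$ of $\mathcal{W}$ are $W_0$ and $\Spec A$. By Lemma \ref{lem-base-change}, the two restrictions are $g_{W_0}$ and $g_{\Spec A}$.
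\end{proof}

\begin{thm}
\label{thm-comparison}
Let $Z$ and $Z'$ be as in Context \ref{ctx-Z}, with regular smoothings $W$ and $W'$. Let $q:Z'\to Z$ be a $k$-morphism such that $\Sigma'=q^{-1}(\Sigma)$ and such that $q$ is \'etale at the points of $\Sigma'$. Then $q^*\cI\simeq\cI'$ and $q^*g_W=g_{W'}$. In particular, $g_W$ does not depend on the regular smoothing $W$.
\end{thm}

\begin{proof}
The base change morphism $q^*\cI\to\cI'$ is the identity of $\Lambda$ outside $\Sigma'$. It is an isomorphism near $\Sigma'$ because $q$ is \'etale there. Both $q^*g_W$ and $g_{W'}$ vanish on $\Lambda$, since fibres have trivial normal bundle. They agree on each $Z'_{(x')}$ by Proposition \ref{prop-local}. Now apply Lemma \ref{lem-local-global} to their difference.
\end{proof}

\section{Linking classes in equal characteristic}
\label{sec-charp}

\begin{context}
\label{ctx-proper}
In this section $Z$ is as in Context \ref{ctx-Z}, is proper over $k$, and has at least one regular smoothing $W$. We write $b_i(Z)=\dim H^i(Z)$.
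\end{context}

By Theorem \ref{thm-comparison}, the map
$$\gamma_Z:H^{n-1}(U)\longrightarrow H^{n+1}(Z)(1)$$
induced by $g_W$ depends only on $Z$. Its kernel contains $H^{n-1}(Z)$, because $g_W$ vanishes on $\Lambda$.

\begin{defn}
We say that $Z$ has \emph{nondegenerate linking} if $\ker\gamma_Z=H^{n-1}(Z)$. Equivalently, $\dim\ker\gamma_Z\leq b_{n-1}(Z)$.
\end{defn}

\subsection{Fibres over a curve}

The next statement is a form of the local invariant cycle theorem in characteristic $p$.

\begin{prop}
\label{prop-fibre}
If $Z$ has a regular smoothing $f:W\to C$ which is proper over a smooth $k$-curve, then $Z$ has nondegenerate linking.
\end{prop}

\begin{proof}
Let $c:\Spec k\to C$ be the point with fibre $Z$. By Lemma \ref{lem-gysin} and proper base change, $\gamma_Z$ is, up to twist, the map
$$H^{n+1}(c^!f_*\Lambda)\longrightarrow H^{n+1}(c^*f_*\Lambda).$$
The variety $W$ is smooth over $k$. Extend scalars to $\bar{\mathbb{Q}}_\ell$. By the decomposition theorem \cite[5.3.8, 5.4.5]{BBD82}, $f_*\Lambda$ is a direct sum of shifts of simple perverse sheaves. On a summand with finite support, $c^!\to c^*$ is an isomorphism.

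Every other summand has the form $\mathcal{F}[-a]$, where $\mathcal{F}$ is the underived direct image of a local system $\mathcal{L}$ on a dense open subset. Let $I_c$ be the inertia group at $c$. For such a summand, $c^*$ is $\mathcal{L}^{I_c}$ placed in degree $a$, and $c^!$ is $H^1(I_c,\mathcal{L})$ placed in degree $a+2$. These two spaces have the same dimension. Only the summands with $a=n-1$ contribute to $\ker\gamma_Z$. Hence
$$\dim\ker\gamma_Z\leq\dim H^{n-1}(c^*f_*\Lambda)=b_{n-1}(Z).\qedhere$$
\end{proof}

\subsection{Ample divisors}

An ample divisor need not move in a pencil, but it does so after passing to a cyclic cover.

\begin{prop}
\label{prop-ample}
If $Z$ is isomorphic to an ample effective divisor on a smooth projective $k$-scheme $Y$, then $Z$ has nondegenerate linking.
\end{prop}

\begin{proof}
Let $F$ be the section of $L=\cO_Y(Z)$ which defines $Z$. Choose $m$ prime to $p$ such that $L^{\otimes m}$ is very ample. By Bertini's theorem, $L^{\otimes m}$ has a section $G$ whose divisor $D$ is smooth, avoids $\Sigma$ and is transverse to $U$.

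Let $Y'\to Y$ be the cyclic cover obtained by adjoining a section $G'$ of $L$ with $G'^{\,m}=G$. Let $q:Z'\to Z$ be its restriction to $Z$. Then $Y'$ is smooth, $q$ is surjective and is \'etale over $\Sigma$, and $Z'$ is smooth outside $q^{-1}(\Sigma)$. The subscheme $F=G'=0$ of $Y'$ is isomorphic to $Z\cap D$, so it is smooth of codimension two. Its blow-up
$$W'=\{t_0F=t_1G'\}\subset Y'\times\bP^1$$
is smooth. It is proper and flat over $\bP^1$, with fibre $Z'$ over $[1:0]$. By Proposition \ref{prop-fibre}, $Z'$ has nondegenerate linking.

Now let $\alpha\in\ker\gamma_Z$. Theorem \ref{thm-comparison} gives $\gamma_{Z'}(q^*\alpha)=q^*\gamma_Z(\alpha)=0$, so $q^*\alpha\in H^{n-1}(Z')$. Thus $q^*\alpha$ has zero image in $\cV'_{x'}$ for every $x'\in q^{-1}(\Sigma)$. Since $q$ is surjective and $\cV'_{x'}\simeq\cV_{q(x')}$, the class $\alpha$ has zero image in every $\cV_x$. By \eqref{eq-defect}, it lies in $H^{n-1}(Z)$.
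\end{proof}

\section{Vanishing cycles and weight-monodromy}
\label{sec-wm}

\subsection{Pure representations}

Let $M$ be a finite-dimensional continuous $\Lambda$-representation of $\Gal(\Kb/K)$. By Grothendieck's monodromy theorem, an open subgroup of $I$ acts through the exponential of a nilpotent operator $N$. There is a canonical decomposition $M=M^{\un}\oplus M^{\nun}$, exact in $M$, where $M^{\un}$ is the largest subspace on which $I$ acts unipotently. We have $M^I=\ker(N|M^{\un})$.

Fix a lift of the geometric Frobenius. We call $M$ \emph{mixed} if its eigenvalues on $M$ are Weil numbers of integral weights. In that case $M=\bigoplus_aM_a$ according to weight, and $NM_a\subset M_{a-2}$. We call $M$ \emph{monodromy-pure of weight $w$} if it is mixed and $N^a:M_{w+a}\to M_{w-a}$ is bijective for all $a\geq0$. The weight-monodromy conjecture for $X_K$ says that $H^i(X_{\Kb})$ is monodromy-pure of weight $i$ for all $i$.

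These notions are unchanged by a finite extension of $K$. The functors $M\mapsto M_a$ are exact. Hence monodromy-pure representations of a given weight are stable under direct summands, extensions, and kernels of morphisms between them.

\begin{lem}
\label{lem-strings}
Let $M$ be mixed.
\begin{enumerate}[(a)]
\item If $M$ is monodromy-pure of weight $n$, then $\ker N$ has weights $\leq n$ and $M/\ker N$ is monodromy-pure of weight $n+1$.
\item The converse holds if $M\simeq M^\vee(-n)$.
\end{enumerate}
\end{lem}

\begin{proof}
As a graded $\Lambda[N]$-module, $M$ is a direct sum of strings. A string of length $m$ and centre $c$ has weights $c-m+1,c-m+3,\dots,c+m-1$. The multiset of pairs $(m,c)$ is determined by $M$, and $M$ is monodromy-pure of weight $n$ exactly when all centres equal $n$. The kernel of $N$ consists of the lowest terms of the strings. Passing to $M/\ker N$ removes the strings of length one and replaces each other pair $(m,c)$ by $(m-1,c+1)$. This proves (a).

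In (b), the hypothesis on $M/\ker N$ shows that strings of length at least two have centre $n$. The centres of the strings of length one are $\leq n$. By self-duality, they form a multiset stable under $c\mapsto 2n-c$. So they also equal $n$.
\end{proof}

\subsection{Inertia invariants}

\begin{context}
\label{ctx-X}
Until the end of Section \ref{subsec-criterion}, $X$ is a regular scheme, proper and flat of pure relative dimension $n\geq2$ over $\cO_K$. We assume that the singular locus $\Sigma$ of its geometric special fibre $Z$ is finite. We put $H=H^n(X_{\Kb})$.
\end{context}

The generic fibre is regular of characteristic zero, hence smooth. The scheme $X_\cO$ is a regular smoothing of $Z$, so we are in Context \ref{ctx-proper}. We will freely replace $K$ by a finite unramified extension, which does not change $X_\cO$. In particular, we assume that the points of $\Sigma$ are rational.

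The morphism $X\to\Spec\cO_K$ is a flat local complete intersection, smooth outside a finite set. Its vanishing cycles are therefore supported on $\Sigma$ and concentrated in degree $n$ \cite[Cor.~2.10]{Ill03}. Let $\Phi_x$ be their stalk at $x$, and put $\Phi=\bigoplus_{x\in\Sigma}\Phi_x$. The specialization map $H^i(Z)\to H^i(X_{\Kb})$ is bijective for $i<n$ and surjective for $i>n$. In the middle degree there is a Galois equivariant exact sequence
\begin{equation}
\label{eq-vanishing}
0\longrightarrow H^n(Z)\longrightarrow H\longrightarrow\Phi\longrightarrow H^{n+1}(Z).
\end{equation}
Inertia acts trivially on $H^i(Z)$. By \cite[3.3.4, 3.3.5]{Del80}, $H^i(Z)$ is mixed of weights $\leq i$, and $H^i(U)$ is mixed of weights $\geq i$.

\begin{lem}
\label{lem-other-degrees}
For $i\neq n$, the representation $H^i(X_{\Kb})$ is unramified and pure of weight $i$. The representation $H^{n+1}(Z)$ is unramified and pure of weight $n+1$.
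\end{lem}

\begin{proof}
For $i\neq n$, $H^i(X_{\Kb})$ is a quotient of $H^i(Z)$, so it is unramified with weights $\leq i$. Poincar\'e duality with degree $2n-i$ gives the opposite inequality. The group $H^{n+1}(Z)=H^{n+1}(Z,\cI)$ is an intersection cohomology group of a proper variety. It is pure by Gabber's theorem \cite[5.3.2, 5.1.14]{BBD82}.
\end{proof}

\begin{prop}
\label{prop-invariants}
We have
$$\dim H^I-b_n(Z)=\dim\ker\gamma_Z-b_{n-1}(Z).$$
Moreover, $H^I/H^n(Z)$ is mixed of weights $\geq n+1$.
\end{prop}

\begin{proof}
Let $X_\eta$ be the generic fibre of $X_\cO$. The Hochschild--Serre spectral sequence for $I$ gives an exact sequence
\begin{equation}
\label{eq-wang}
0\longrightarrow H^{n-1}(X_{\Kb})_I(-1)\longrightarrow H^n(X_\eta)\longrightarrow H^I\longrightarrow0.
\end{equation}
Its first term has dimension $b_{n-1}(Z)$, because $H^{n-1}(X_{\Kb})=H^{n-1}(Z)$.

On the other hand, $H^i(X_\cO)=H^i(Z)$ by proper base change. By Lemma \ref{lem-gysin}, the localization sequence of $Z\subset X_\cO$ gives a Frobenius equivariant exact sequence
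\begin{equation}
\label{eq-localization}
0\longrightarrow H^n(Z)\longrightarrow H^n(X_\eta)\longrightarrow H^{n-1}(U)(-1)\xrightarrow{\ \gamma_Z(-1)\ }H^{n+1}(Z).
\end{equation}
The first map is injective because its composite with $H^n(X_\eta)\to H$ is injective by \eqref{eq-vanishing}. Computing $\dim H^n(X_\eta)$ from \eqref{eq-wang} and from \eqref{eq-localization} gives the formula.

Finally, $H^I/H^n(Z)$ is a quotient of $H^n(X_\eta)/H^n(Z)$. The latter embeds in $H^{n-1}(U)(-1)$, which has weights $\geq n+1$.
\end{proof}

\begin{cor}
\label{cor-easy}
If $H$ is monodromy-pure of weight $n$, then $H^I=H^n(Z)$.
\end{cor}

\begin{proof}
By Lemma \ref{lem-strings}(a), $H^I$ has weights $\leq n$. Its quotient $H^I/H^n(Z)$ has weights $\geq n+1$, so it is zero.
\end{proof}

\subsection{Weights of vanishing cycles}

We use the following case of \cite[Theorem 9.6]{Sch12}: \emph{the weight-monodromy conjecture holds for smooth hypersurfaces in $\bP^{n+1}_K$.}

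\begin{prop}
\label{prop-local-purity}
The representation $\Phi^{\nun}$ is monodromy-pure of weight $n$, and $\Phi^{\un}$ is monodromy-pure of weight $n+1$.
\end{prop}

\begin{proof}
It suffices to prove the same assertions for each $\Phi_x$. This representation depends only on an \'etale neighbourhood of $x$. By Lemma \ref{lem-globalization}, and since the assertions pass to direct summands, we may assume that $X$ is a hypersurface in $\bP^{n+1}_{\cO_K}$.

Then $H$ is monodromy-pure of weight $n$ by Scholze's theorem, and $H^n(Z)=H^I$ by Corollary \ref{cor-easy}. The sequence \eqref{eq-vanishing} gives $\Phi^{\nun}\simeq H^{\nun}$, which proves the first assertion. It also shows that $\Phi^{\un}$ is an extension of a subrepresentation of $H^{n+1}(Z)$ by $H^{\un}/\ker N$. Both are monodromy-pure of weight $n+1$, by Lemmas \ref{lem-other-degrees} and \ref{lem-strings}(a).
\end{proof}

\subsection{Comparison between weight-monodromy and linking}
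\label{subsec-criterion}

\begin{thm}
\label{thm-criterion}
In Context \ref{ctx-X}, the following are equivalent:
\begin{enumerate}[(i)]
\item the weight-monodromy conjecture holds for the $\ell$-adic cohomology of $X_K$;
\item the specialization map $H^n(Z)\to H^n(X_{\Kb})^I$ is surjective;
\item $Z$ has nondegenerate linking.
\end{enumerate}
In particular, whether (i) holds depends only on the $k$-scheme $Z$, and not on $X$ or $K$.
\end{thm}

\begin{proof}
Proposition \ref{prop-invariants} shows that (ii) and (iii) are equivalent. Corollary \ref{cor-easy} shows that (i) implies (ii).

Assume (ii). By Lemma \ref{lem-other-degrees}, we only have to consider $H$. By \eqref{eq-vanishing} and Proposition \ref{prop-local-purity}, $H$ is mixed, and $H^{\nun}\simeq\Phi^{\nun}$ is monodromy-pure of weight $n$. The kernel of $N$ on $H^{\un}$ is $H^I=H^n(Z)$, which has weights $\leq n$. Moreover,
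$$H^{\un}/\ker N\simeq\ker\big(\Phi^{\un}\to H^{n+1}(Z)\big).$$
This is the kernel of a morphism between monodromy-pure representations of weight $n+1$, so it is monodromy-pure of weight $n+1$. Poincar\'e duality gives $H^{\un}\simeq(H^{\un})^\vee(-n)$. By Lemma \ref{lem-strings}(b), $H^{\un}$ is monodromy-pure of weight $n$.
\end{proof}

\begin{thm}
\label{thm-cases}
In Context \ref{ctx-X}, the weight-monodromy conjecture holds for $X_K$ in each of the following cases:
\begin{enumerate}[(1)]
\item $Z$ is an ample effective divisor on a smooth projective $k$-scheme;
\item $Z$ is a closed fibre of a flat proper morphism between smooth $k$-varieties;
\item $b_{n-1}(Z)=b_{n+1}(Z)$.
\end{enumerate}
\end{thm}

\begin{proof}
We check condition (iii) of Theorem \ref{thm-criterion}. In case (1) it is Proposition \ref{prop-ample}.

In case (2), write $Z=f^{-1}(b)$ with $f:W\to B$. If $\Sigma$ is empty there is nothing to prove. At $x\in\Sigma$ the tangent space of $Z$ has dimension $n+1$, so the image of $df_x$ is a hyperplane of $T_bB$. Choose a smooth locally closed curve $C\subset B$ through $b$ whose tangent line lies in none of these finitely many hyperplanes. Then $f^{-1}(C)$ is smooth along $Z$. By properness, it becomes smooth after shrinking $C$. Now apply Proposition \ref{prop-fibre}.

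In case (3), $H^{n-1}(U)$ is dual to $H^{n+1}_c(U)=H^{n+1}(Z)$. Hence $H^{n-1}(U)=H^{n-1}(Z)$, and the condition is automatic.
\end{proof}

\subsection{Zero loci of ample vector bundles}

To apply Theorem \ref{thm-cases} we need the singularities to be isolated. For ample divisors this is forced by regularity.

\begin{lem}
\label{lem-finite}
Let $Y$ be a smooth projective $\cO$-scheme, and let $X\subset Y$ be an ample effective divisor which is regular and flat over $\cO$. Then the singular locus of $X_k$ is finite.
\end{lem}

\begin{proof}
Suppose that the singular locus contains an integral projective curve. Let $\tau:C\to Y_k$ be given by its normalization. We will construct a nowhere vanishing section of $\tau^*\cO_Y(X)$. This contradicts ampleness, since $\tau$ is finite.

As $H^2(C,T_C)=0$, the curve $C$ has a smooth lifting $\tilde C$ over $\cO/\pi^2$. As $Y$ is smooth, $\tau$ lifts locally on $C$ to morphisms $\tilde\tau$ from $\tilde C$ to $Y$. Let $F$ be a local equation of $X$. Both $\tau^*F$ and the section $\tau^*(dF)$ of $\tau^*\Omega_{Y_k}$ vanish at every closed point of $C$, so they are zero. Thus $\tilde\tau^*F=\pi c$ for a unique local function $c$ on $C$. Two liftings of $\tau$ differ by $\pi$ times a section of $\tau^*T_{Y_k}$. Since $\tau^*(dF)=0$, they give the same $c$. Replacing $F$ by $uF$ multiplies $c$ by $\tau^*u$. So the functions $c$ glue to a section of $\tau^*\cO_Y(X)$.

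Let $z\in C$ be a closed point, put $y=\tau(z)$, and let $\fm$ be the maximal ideal of $\cO_{Y,y}$. As $X_k$ is singular at $y$, we have $F\equiv a\pi\pmod{\fm^2}$ for some $a\in\cO$. As $X$ is regular, $a$ is a unit. Choose an $\cO/\pi^2$-point of $\tilde C$ through $z$. The induced local homomorphism $\cO_{Y,y}\to\cO/\pi^2$ kills $\fm^2$. Hence $c(z)$ is the residue of $a$, which is not zero.
\end{proof}

We can now prove the result announced in the introduction.

\begin{thm}
\label{thm-main}
Let $Y$ be a smooth projective $\cO_K$-scheme of pure relative dimension $n+r$. Let $E$ be an ample vector bundle of rank $r\geq1$ on $Y$, and let $X$ be the zero scheme of a section of $E$. Assume that $X$ is regular, and flat of pure relative dimension $n$ over $\cO_K$. Then $H^i(X_{\Kb},\Ql)$ is monodromy-pure of weight $i$, for all $i$ and all $\ell\neq p$.
\end{thm}

\begin{proof}
The conjecture is known in dimension at most one, so we assume $n\geq2$. If $r=1$, Lemma \ref{lem-finite} places us in Context \ref{ctx-X}, and Theorem \ref{thm-cases}(1) applies.

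We reduce the general case to this one by the Cayley trick. The scheme $P=\mathrm{Proj}(\mathrm{Sym}\,E)$ is smooth and projective over $\cO_K$, and $\cO_P(1)$ is ample. The section of $E$ defines a section of $\cO_P(1)$, with zero scheme $D\subset P$. If $s_1,\dots,s_r$ are the components of the section in a local frame of $E$, then $D$ has the equation
$$u_1s_1+\dots+u_rs_r=0,$$
where the $u_i$ are homogeneous coordinates on the fibres of $P\to Y$.

The section does not vanish identically on any component of $Y_k$, so $D$ is a divisor which is flat over $\cO_K$. We check that $D$ is regular. Over $Y\setminus X$ it is a projective bundle. At a point of $X$, the $s_i$ are part of a regular system of parameters of $Y$, because $X$ is regular of codimension $r$. They remain so at every point of $P$ above it. At such a point one of the $u_i$ can be normalized to $1$, so $\sum u_is_i$ does not lie in the square of the maximal ideal. By the case $r=1$, the conjecture holds for $D_K$.

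Let $\rho:Q\to X_K$ be the restriction of $P\to Y$. It is a $\bP^{r-1}$-bundle, and the inclusion $\iota:Q\to D_K$ has codimension $r-1$. Consider the Galois equivariant maps
$$H^i(X_{\Kb})\xrightarrow{\ \iota_*\rho^*\ }H^{i+2r-2}(D_{\Kb})(r-1)\xrightarrow{\ \rho_*\iota^*\ }H^i(X_{\Kb}).$$
By the self-intersection and projection formulas, their composite is multiplication by the degree of $c_{r-1}$ of the normal bundle of $\iota$ on a fibre of $\rho$. On such a fibre the normal bundle is the kernel of $\cO_{\bP^{r-1}}^{\oplus r}\to\cO_{\bP^{r-1}}(1)$, so this degree is $(-1)^{r-1}$. Thus $H^i(X_{\Kb})$ is a direct summand of $H^{i+2r-2}(D_{\Kb})(r-1)$, which is monodromy-pure of weight $i$.
\end{proof}

We end with a consequence of Theorem \ref{thm-cases} in which $X$ need not be a zero locus.

\begin{cor}
\label{cor-ramified}
Fix $p$, an integer $m$ and a numerical polynomial $\chi$ of degree $n\geq 2$. There is an integer $e_0$ with the following property. Let $K/\mathbb{Q}_p$ have ramification index $e\geq e_0$, and let $X\subset\bP^m_{\cO_K}$ be as in Context \ref{ctx-X}, with Hilbert polynomial $\chi$. Then the weight-monodromy conjecture holds for $X_K$.
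\end{cor}

\begin{proof}
Let $\mathrm{Hilb}$ be the Hilbert scheme of $\bP^m_k$ for the polynomial $\chi$, and let $R$ be the henselization of $k[t]$ at $(t)$. By Greenberg's approximation theorem \cite[Theorem 1]{Gre66}, applied to a finite affine cover of $\mathrm{Hilb}$, there is $e_0\geq2$ such that every point of $\mathrm{Hilb}(R/t^{e_0})$ agrees modulo $t^2$ with a point of $\mathrm{Hilb}(R)$.

We have $\cO/p\simeq k[t]/t^e$, with $\pi$ corresponding to $t$. So if $e\geq e_0$, there is a flat projective $R$-scheme $W$ whose reduction modulo $t^2$ is isomorphic to $X_{\cO/\pi^2}$. The embedding dimension at a closed point of $Z$ depends only on this reduction. Hence $W$ is regular along $Z$. Spreading out and shrinking, we obtain a proper regular smoothing of $Z$ over a smooth $k$-curve. Now apply Theorem \ref{thm-cases}(2).
\end{proof}

\appendix
\section{Globalization of an isolated singularity}

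The following lemma is a standard consequence of finite determinacy; compare \cite{Org03}. We include a proof because we need the global model to be a hypersurface.

\begin{lem}
\label{lem-globalization}
In Context \ref{ctx-X}, let $x\in\Sigma$. After a finite unramified extension of $K$, there is a regular flat hypersurface $X'\subset\bP^{n+1}_{\cO_K}$, smooth over $\cO_K$ outside a single closed point $x'$, such that $(X,x)$ and $(X',x')$ have a common \'etale neighbourhood over $\cO_K$.
\end{lem}

\begin{proof}
All the data are of finite presentation, so we may work over $\cO$. Put $B=\widehat{\cO}[[x_0,\dots,x_n]]$, with maximal ideal $\fn$. Write the completed local ring of $X_\cO$ at $x$ as $B/F$, and let $J\subset\fn$ be the ideal generated by the partial derivatives $\partial_iF$. As $x$ is an isolated non-smooth point, $\fn^c\subset(F)+J$ for some $c\geq 1$.

\emph{Step 1.} We claim that if $F'\equiv F\pmod{\fn^{2c+1}}$, then $B/F'\simeq B/F$ as $\cO$-algebras. We have $F'-F\in\fn F+\fn J^2$. After multiplying $F'$ by a unit, we may therefore write
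$$F'=F+\sum_{i,j}h_{ij}\,\partial_iF\,\partial_jF,\qquad h_{ij}\in\fn.$$
Put $\xi_i=\sum_jy_{ij}\partial_jF$, with unknowns $y_{ij}$. Taylor's formula gives
$$F(x+\xi)=F+\sum_{i,j}\big(y_{ij}+Q_{ij}(y)\big)\,\partial_iF\,\partial_jF,$$
where the $Q_{ij}\in B[[y]]$ have order at least two in $y$. The equations $y_{ij}+Q_{ij}(y)=h_{ij}$ have a solution in $\fn$, by successive approximation. Then $\xi_i\in\fn^2$, so $x\mapsto x+\xi$ is an automorphism of $B$, and it takes $F$ to $F'$.

\emph{Step 2.} Choose a polynomial $P\in\cO[x_0,\dots,x_n]$ with $P\equiv F\pmod{\fn^{2c+1}}$. Choose $d\geq\max(\deg P,2c+2)$, and homogenize $P$ to degree $d$ with a new variable $z$. Let $x'$ be the point $x_0=\dots=x_n=0$ of $\bP^{n+1}_k$. Let $M$ be the $\cO$-module of forms of degree $d$ in $x_0,\dots,x_n,z$ which lie in the ideal $(x_0,\dots,x_n)^{2c+1}$.

At a closed point $y\neq x'$ of $\bP^{n+1}_k$, some $x_i$ does not vanish. The multiples of $x_i^{2c+1}$ show that $M\otimes k$ surjects onto the space of first-order jets at $y$. So the $G\in M\otimes k$ for which $P+G$ is singular at $y$ form an affine subspace of codimension $n+2$. Since $y$ ranges over a variety of dimension $n+1$, a general $G$ gives a hypersurface of $\bP^{n+1}_k$ which is smooth outside $x'$. Lift such a $G$ to $M$, and let $X'$ be the flat hypersurface $P+G=0$.

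\emph{Step 3.} By Step 1, the completed local rings of $X_\cO$ at $x$ and of $X'$ at $x'$ are isomorphic over $\cO$. By Artin's theorem \cite[Cor.~2.6]{Art69}, the two points have a common \'etale neighbourhood. In particular, $X'$ is regular at $x'$, and $x'$ is isolated in the non-smooth locus of $X'$ over $\cO$. This locus is proper over $\cO$ and meets the special fibre only in $x'$, so it equals $\{x'\}$. Hence $X'$ is regular.
\end{proof}

\end{document}
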